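# A square root off the curse of dimensionality: Hopcroft's problem and kernel sums beyond the fast multipole method

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known algorithms for Hopcroft's problem and for high-precision kernel summation in dimension $d$ take time $n^{2-\Theta(1/d)}$, up to factors polynomial in the bit length. We improve this to $n^{2-\Omega(1/\sqrt{d\log d})}$. We also show that the Gauss transform and the $n$-body problem, at $p\ge d$ bits of precision, take truly subquadratic time whenever the multipole expansion has polynomially many terms, however large the polynomial. Under the Orthogonal Vectors hypothesis, this is exactly where truly subquadratic time ends. The algorithms are unconditional. They rest on one idea: lift each Fourier phase from $\mathbb R/\mathbb Z$ to $\mathbb R$ at random, with mean zero.

## 1. Introduction

We are given targets $x_1,\dots,x_n\in\mathbb R^d$, sources $y_1,\dots,y_n\in\mathbb R^d$ and weights $w_j$, all written as $B$-bit fixed-point numbers. The task is to compute the kernel sums
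$$\sum_j w_jK(x_i,y_j),\qquad i=1,\dots,n.$$
Alman, Chu, Schild and Song [ACSS20] asked for which kernels and dimensions this can be done quickly. In particular, they asked whether the fast multipole method's exponential dependence on $d$ is necessary. Two kernels represent the smooth and non-smooth extremes.

- The **Gauss transform at precision $p$** has $K=e^{-\|x-y\|^2}$ and allows error $2^{-p}\|w\|_1$. An expansion of order $p$ has $R=\binom{d+p}{d}$ terms.
- **Hopcroft's problem**, in its counting form, has integer points, unit weights and $K=[\langle x,y\rangle=0]$. It counts point–hyperplane incidences.

### Best previous results

**Gauss transform.** The fast multipole method takes time $np^{O(d)}$ [GR87, GS91, ACSS20]. Together with brute force, this gives $n^{2-\Omega(1/d)}p$. Expansion methods beat $n^2$ only while the number of terms is below a fixed power of $n$. Coresets [PT20] need $2^p<n$. For $d,p=\Theta(\log n)$ with large constants, truly subquadratic time was known only for squared diameter $o(\log n)$ [AA22]; see the table in [AG24].

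**Hopcroft's problem.** For points and hyperplanes in $\mathbb R^d$, the best bound is $O(n^{2-2/(d+1)})$ [CZ24], with an exponent unchanged since [Mat93]. Saha, Xu and Ye [SXY26] list $n^{2-\Theta(1/d)}$ as the state of the art for integer inputs as well.

**Boolean points.** Alman and Williams [AW15] handle Hamming distances in dimension $c\log n$ in time $n^{2-\Omega(1/(c\log^2c))}$.

**Lower bounds.** The bounds in [ACSS20] were stated under SETH, whose refutation has since been announced [Ope26, Cla26]. The Orthogonal Vectors hypothesis (OVH) remains open [Chu26]. Under OVH, the exponent of Hopcroft's problem tends to 2 as $d$ grows [SXY26]. In low dimension, Alman and Guan [AG24] prove conditional quadratic hardness of the Gauss transform when $d\log p\ge \log n\cdot\log d\cdot 2^{\Theta(\log^*n)}$.

### New results

All algorithms are randomized, run on the word RAM and succeed with high probability. Logarithms are base 2.

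**Theorem 1.** Let $d\ge2$, possibly growing with $n$, and put $T=n^{2-\Omega(1/\sqrt{d\log d})}\operatorname{poly}(d,B,\log n)$.

- **(a)** Hopcroft's problem can be solved in time $T$.
- **(b)** For points in $\{0,\dots,U-1\}^d$ and *every* kernel $f(\|x-y\|^2)$, given as a table of $B$-bit values, all kernel sums can be computed exactly in time $U^2T$.
- **(c)** The Gauss transform can be computed in time $\operatorname{poly}(p)\,T$.

**Theorem 2.** Fix any $c\ge2$. If $d\le p$ and $R\le n^c$, the Gauss transform can be computed in time
$$n^{2-\Omega(1/(c\log^2c))}\operatorname{poly}(p,B,\log n).$$

In particular, for every constant $C$, dimension $C\log n$ with error $n^{-C}$ takes truly subquadratic time, with no restriction on the diameter. Theorems 1(c) and 2 extend to the $n$-body problem and to Laplacian systems (Corollary 9).

Let $\#\mathrm{OV}_C$ be the following problem: given $n$ vectors $a_i$ and $n$ vectors $b_j$ in $\{0,1\}^m$ with $m\le C\log n$, count for each $i$ the $b_j$ orthogonal to $a_i$. Say that $\#\mathrm{OV}$ has a *uniform saving* if some $\varepsilon>0$ gives time $O(n^{2-\varepsilon})$ for every $C$. OVH implies that it has none.

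**Theorem 3.**

- **(a)** Suppose $\#\mathrm{OV}$ has no uniform saving. Then for every $\varepsilon>0$ there is a $c$ with the following property. For any efficiently computable $d(n)\le p(n)\le n^{o(1)}$ with $R\ge n^c$, the Gauss transform with $B=O(p)$ has no $O(n^{2-\varepsilon})$-time algorithm.
- **(b)** If $\#\mathrm{OV}$ has a uniform saving, then Theorem 2 holds with a saving independent of $c$.

So for $d\le p\le n^{o(1)}$, the Gauss transform is truly subquadratic when $R=n^{O(1)}$, and under OVH it needs time $n^{2-o(1)}$ when $R=n^{\omega(1)}$.

**Limitations.** The constants are poor, so Theorem 1 improves on earlier bounds only for large $d$. It does not apply to the real RAM. It does not improve exact bichromatic closest pair with coordinates as large as $n$. The case $p=O(\log n)$, $d=\omega(\log n)$ remains open.

### Method and credit

A function of $\langle x,y\rangle \bmod P$ is a combination of $P$ Fourier modes. The phase of each mode is a sum of $m=d\log P$ terms, one for each bit of $x$, and each term matters only modulo 1. We choose real representatives at random with mean zero. The phase is then $O(\sqrt{m\ell})$, except with probability $2^{-\ell}$. For $\ell\approx\log P$, a Taylor polynomial of degree $O(\sqrt d\log P)$ therefore suffices. The kernel matrix is thus close, on most entries, to a matrix of rank $P^{\tilde O(\sqrt d)}$.

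Turning such an approximation into an algorithm by blocking and rectangular matrix multiplication is the polynomial method of [Wil14, AWY15, AW15]. The degree $\sqrt{m\ell}$ appears in [AW15] for unweighted sums of bits; the lift achieves it for arbitrary weights. The lift is a form of randomized rounding [RT87].

Section 4 adapts the multimodular reductions of [KU11, BGGKU22]. Section 6 uses interpolation over scalings from [ACSS20, AG24] and chunk encodings as in [CW19].

### Conventions

Write $\psi(t)=\exp(2\pi\mathrm i t)$. We may assume that $d,p,B$ and the degree $q$ used below are at most $n$, since otherwise brute force meets the stated bounds. By linearity, $b$-bit weights (signed or complex) reduce to $O(b)$ instances with $0/1$ weights, and likewise for kernel values. We call this *splitting into bits*. We use
$$\binom{a+b}{b}=\sum_k\binom ak\binom bk\le\sum_k\frac{(ab)^k}{k!^2}\le e^{2\sqrt{ab}}.\tag{1}$$
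We also use Coppersmith's theorem [Cop82; see Wil14]: an $N\times N^{0.17}$ and an $N^{0.17}\times N$ matrix of $O(\log N)$-bit integers can be multiplied in time $N^2\operatorname{polylog}N$.

## 2. Random lifts

**Proposition 4.** There is an absolute constant $\gamma\in(0,1/10)$ such that the following holds. Let $c\ge2$, possibly depending on $n$, and let
$$Q=n^{\gamma/(c\log c)},\qquad m\le c\log n,\qquad 1\le G,P\le Q.$$
We are given $u_i\in\{0,1\}^m$, functions $g_i:\mathbb Z_P\to\{0,1\}$, vectors $v_j\in\mathbb Z_P^m$ and weights $w_j\in\{0,1\}$. Cut $[n]$ into $\lceil n/G\rceil$ blocks $J$ of size at most $G$. Then all the sums
$$S_{i,J}=\sum_{j\in J}w_j\,g_i(\langle u_i,v_j\rangle)$$
can be computed in time $(n^2/G)\operatorname{poly}(m,\log n)$.

*Proof.* Put $L=\log n$ and $\ell=\log Q$. If $\ell<5$, use brute force. Otherwise set
$$h=\lceil\log c\rceil,\quad k=\Big\lceil\frac{cL}h\Big\rceil\le\frac{2cL}{\log c},\quad \tau=\frac{\sqrt{2\gamma}\,L}{\log c},\quad \Delta=\lceil70\tau\rceil .$$
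Then $\tau^2\ge k\ell$, $\tau\ge\ell$ and $\Delta\le101\sqrt\gamma L/\log c$.

*Step 1: encoding.* Pad the vectors with zeros and cut them into $k$ chunks of $h$ coordinates. Index $D=k2^h$ new coordinates by pairs $(t,a)\in[k]\times\{0,1\}^h$, and define
$$\chi_i(t,a)=[u_i^{(t)}=a],\qquad \phi_j(t,a)=\langle a,v_j^{(t)}\rangle\in\mathbb Z_P .$$
The vector $\chi_i$ has exactly $k$ ones, and $\langle\chi_i,\phi_j\rangle=\langle u_i,v_j\rangle$. We call $\chi_i$ the *chunk encoding* of $u_i$.

*Step 2: lifting.* For each $j$, each $\xi\in\mathbb Z_P$ and each coordinate $(t,a)$, let $\theta\in[0,1)$ be the fractional part of $\xi\phi_j(t,a)/P$. Independently set
$$\lambda_{j\xi}(t,a)=\begin{cases}\theta-1&\text{with probability }\theta,\\ \theta&\text{otherwise.}\end{cases}$$
Put $\sigma_{ij\xi}=\langle\chi_i,\lambda_{j\xi}\rangle$. For every outcome, $\sigma_{ij\xi}\equiv\xi\langle u_i,v_j\rangle/P \pmod 1$. Fourier inversion on $\mathbb Z_P$ gives
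$$S_{i,J}=\sum_{j\in J}\sum_{\xi}w_j\,\hat g_i(\xi)\,\psi(\sigma_{ij\xi}),\qquad|\hat g_i(\xi)|\le1.\tag2$$

Each $\sigma_{ij\xi}$ is a sum of $k$ independent mean-zero variables, each confined to an interval of length 1. By Hoeffding's inequality,
$$\Pr[|\sigma_{ij\xi}|>\tau]\le2e^{-2\tau^2/k}\le2e^{-2\ell}.$$
Call $(i,J)$ *good* if $|\sigma_{ij\xi}|\le\tau$ for all $j\in J$ and all $\xi$. Since $GP\le4^\ell$, a fixed pair is good with probability at least $1-2(4/e^2)^\ell\ge0.9$.

*Step 3: truncation.* Replace $\psi(\sigma)$ in (2) by $\sum_{r<\Delta}(2\pi\mathrm i\sigma)^r/r!$, and call the result $\tilde S_{i,J}$. For $|\sigma|\le\tau$, the truncation error is at most
$$(2\pi\tau)^\Delta/\Delta!\le(2\pi e/70)^\Delta\le4^{-\Delta}.$$
So every good pair has $|\tilde S_{i,J}-S_{i,J}|\le4^{\ell-\Delta}<1/8$.

*Step 4: one matrix product.* By the multinomial theorem,
$$\tilde S_{i,J}=\sum_{\xi}\ \sum_{\alpha\in\mathbb N^D,\ |\alpha|<\Delta}\Big(\hat g_i(\xi)\chi_i^\alpha\Big)\Big(\sum_{j\in J}w_j\frac{(2\pi\mathrm i\lambda_{j\xi})^\alpha}{\alpha!}\Big).$$
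This is a matrix product with inner dimension at most $P\binom{D+\Delta}{\Delta}$. Since $2^h\le2c$, we have $D/\Delta\le c^2/(20\sqrt\gamma)$, and hence $e(1+D/\Delta)\le c^2/\sqrt\gamma$. For a small enough absolute constant $\gamma$,
$$\log\binom{D+\Delta}{\Delta}\le\Delta\log\frac{c^2}{\sqrt\gamma}\le101\sqrt\gamma\Big(2+\tfrac12\log\tfrac1\gamma\Big)L\le\frac L{20}.$$
Also $P,G\le n^{1/20}$. The inner dimension is therefore at most $n^{0.1}$, and all entries have magnitude at most $G(2\pi)^\Delta\le n$.

Compute both factors to accuracy $n^{-3}$, in time $n^{1.1}\operatorname{polylog}n$. This changes each entry of the product by less than $1/8$. Split the rows into $G$ groups of at most $N=\lceil n/G\rceil$ rows. Since $n^{0.1}\le N^{0.17}$, Coppersmith's theorem gives the product in time $GN^2\operatorname{polylog}n$.

Rounding recovers $S_{i,J}$ for every good pair. Repeat with $O(\log n)$ independent lifts and take the majority value for each pair. ∎

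**Corollary 5.**

- **(i)** Allow any modulus $P$, and $b$-bit integer weights and values of $g_i$. Then the sums $\sum_jw_jg_i(\langle u_i,v_j\rangle)$ can be computed in time $(n^2P/Q)\operatorname{poly}(m,b,\log(nP))$.
- **(ii)** For $d\ge2$, Proposition 4 and part (i) hold for vectors $u_i,v_j\in\mathbb Z_P^d$, with $d$ in place of $m$ in the time bounds and with $Q=n^{\beta_d}$, where $\beta_d=\Omega(1/\sqrt{d\log d})$.

*Proof.* (i) If $P>Q$, use brute force. Otherwise split into bits and take $G=\lfloor Q\rfloor$.

(ii) Take $c=2\sqrt{d/\log d}$ and $\beta_d=\gamma/(c\log c)$. Then $c\ge\max(2,d^{1/4})$, so $c^2\log c\ge d$. We may assume $2\le P\le Q$. Replace each coordinate of $u_i$ by its binary digits, and each coordinate $z$ of $v_j$ by $(z,2z,4z,\dots)$. This preserves inner products. The new dimension is
$$d\lceil\log P\rceil\le2d\log Q=\frac{2\gamma d\log n}{c\log c}\le c\log n.\qquad∎$$

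## 3. Hopcroft's problem and arbitrary kernels

*Proof of Theorem 1(a).* A nonzero inner product $\langle x_i,y_j\rangle$ has at most $s=2B+\log d$ prime factors. Let $Q=n^{\beta_d}$ and $G=\lfloor Q/(20s\log Q)\rfloor$. If $Q<2$ or $G<1$, brute force meets the bound.

Otherwise choose a uniformly random prime $P\le Q$. By Chebyshev's bound there are at least $Q/(2\log Q)$ choices. Use Corollary 5(ii) to count, for every $i$ and every block $J$, the indices $j\in J$ with $\langle x_i,y_j\rangle\equiv0\pmod P$. This takes time $(n^2/G)\operatorname{poly}(d,B,\log n)$.

The count for $(i,J)$ equals the true count unless $P$ divides one of at most $G$ nonzero inner products. That happens with probability at most $2Gs\log Q/Q\le0.1$. Take the majority over $O(\log n)$ independent primes, then sum over the blocks. ∎

*Proof of Theorem 1(b).* Let $P=dU^2$, so that every squared distance is determined by its residue modulo $P$. Apply Corollary 5(ii) in dimension $d+1$, with
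$$u_i=(x_i,1),\qquad v_j=(-2y_j,\|y_j\|^2),\qquad g_i(z)=f\big((\|x_i\|^2+z)\bmod P\big).\qquad∎$$

The kernel may also depend on $i$. By binary search, the same bound gives all exact nearest and farthest distances on the grid.

## 4. Polynomial kernels

A *polynomial kernel sum* is $\sum_jw_jF(\langle x_i,y_j\rangle)$, where $F\in\mathbb Z[z]$ has degree at most $q$ and all inputs are $B$-bit integers.

The outputs have $\operatorname{poly}(d,q,B,\log n)$ bits. By the Chinese remainder theorem, it suffices to compute them modulo all primes up to $\operatorname{poly}(d,q,B,\log n)$. Corollary 5(ii) therefore computes them exactly in time
$$n^{2-\beta_d}\operatorname{poly}(d,q,B,\log n).\tag3$$
The next theorem does better when $q$ is close to $d$.

**Theorem 6.** Fix $c\ge2$. If $q\ge\max(d,\log n)$ and $d\log(2q/d)\le c\log n$, polynomial kernel sums can be computed exactly in time $n^{2-\Omega(1/(c\log^2c))}\operatorname{poly}(q,B)$.

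For $U\ge2$, let $\mathrm{Mom}(U)$ be the following problem. Given points in $\{0,\dots,U-1\}^d$ and $0/1$ weights, compute
$$M_{ik}=\sum_jw_j\binom{\langle x_i,y_j\rangle}{k}\qquad(i\le n,\ 0\le k\le q).$$
Every integer polynomial of degree at most $q$ is an integer combination of these binomial coefficients. So $\mathrm{Mom}(U)$ gives all polynomial kernel sums on such points.

**Lemma 7.** Let $q\ge\max(d,\log n)$ and let $1\le t\le d$ be an integer. Then $\mathrm{Mom}(U)$ reduces to $e^{4\sqrt{dt}}\operatorname{poly}(q,\log U)$ instances of $\mathrm{Mom}(U')$, where $U'\le\kappa(q/t)\log U$ and $\kappa$ is an absolute constant. The extra work per instance is $n\operatorname{poly}(q,\log U)$.

*Proof.* We have
$$0\le M_{ik}\le n\binom{qU^2}{q}\le2^q(eU^2)^q\le U^{5q}.$$
Let $V=\lceil\kappa_0(q/t)\log U\rceil$, where $\kappa_0$ is a large constant. By the prime number theorem, the primes $r\in(V,2V]$ satisfy $\prod_r r^t\ge2^{tV/2}>U^{5q}$. It therefore suffices to find $M_{ik}\bmod r^t$ for each such prime.

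The exponent of $r$ in $k!$ is at most $q/(r-1)\le t$. So it suffices to find $k!M_{ik}\bmod r^{2t}$.

Write $x=x^0+rx^1$ and $y=y^0+ry^1$, where the entries of $x^0,y^0$ lie in $[0,r)$. With $X=(x^1,x^0)$ and $Y=(y,y^1)$,
$$\langle x,y\rangle=\langle x^0,y^0\rangle+r\langle X,Y\rangle .$$
Taylor expansion of the integer polynomial $k!\binom zk$ gives polynomials $F_{ka}\in\mathbb Z[z]$ of degree at most $q$ with
$$k!\binom{\langle x,y\rangle}{k}\equiv\sum_{a<2t}r^a\langle X,Y\rangle^aF_{ka}(\langle x^0,y^0\rangle)\pmod{r^{2t}}.$$
Expand the powers into monomials $X^\alpha Y^\alpha$. By (1), there are at most $\binom{2d+2t}{2t}\le e^{4\sqrt{dt}}$ of them. For each $\alpha$ we need polynomial kernel sums on the points $x_i^0,y_j^0$ with weights $w_jY_j^\alpha$. Splitting these $O(t\log U)$-bit weights into bits gives instances of $\mathrm{Mom}(2V)$. ∎

*Proof of Theorem 6.* The reduction modulo primes used for (3) gives $\operatorname{poly}(q,B)$ instances of $\mathrm{Mom}(U)$ with $\log U=O(\log n)=O(q)$. One application of Lemma 7 with $t=1$ makes $U=O(q^2)$.

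Let $\eta>0$ be a constant, smaller than a suitable absolute constant, and put $A=q/(\eta d)\ge1/\eta$. While $U>A^2$, apply Lemma 7 with $t=\lceil\eta d/\log U\rceil$. Each round gives
$$U'\le\kappa A\log^2U\le\kappa\sqrt U\log^2U\le U^{3/4}.$$

We first count the final instances. Note that $d\le c\log n$.

- If $q\ge d^2$, then initially $U=O(A^4)$, so there are $O(1)$ rounds.
- Otherwise $q=O(\log^2n)$, and there are $O(\log\log q)$ rounds.

In both cases, the polynomial factors in Lemma 7 multiply to $n^{o(1)}\operatorname{poly}(q)$. Since $\log U$ decreases geometrically,
$$\sum_{\text{rounds}}\sqrt{dt}\le\sum_{\text{rounds}}\Big(d\sqrt{\eta/\log U}+\sqrt d\Big)=O(d\sqrt\eta)+o(\log n).$$
The number of final instances is therefore
$$n^{O(c\sqrt\eta)+o(1)}\operatorname{poly}(q,B).\tag4$$

In a final instance $U\le A^2$. The binary expansion of a point has length $d\lceil\log U\rceil\le c'\log n$, where $c'=2c(1+\log(1/\eta))$. Apply Corollary 5(i) with $P=dU^2$ and $g(z)=\binom zk$, for each $k\le q$. This solves the instance in time $n^{2-\gamma/(c'\log c')}\operatorname{poly}(q)$.

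Finally take $\eta=\eta_0c^{-6}$. The exponent in (4) is $O(\sqrt{\eta_0}/c^2)+o(1)$. The saving in each final instance is $\Omega\big(1/(c\log^2c\cdot\log^2(1/\eta_0))\big)$. For a small absolute constant $\eta_0$, the first is at most half the second. ∎

Taking $F$ to be a scaled Taylor polynomial of $\exp$ also gives truly subquadratic softmax attention, for every constant $C$, with head dimension $C\log n$, logits bounded by $C\log n$ and error $n^{-C}$.

## 5. The Gauss transform and the $n$-body problem

Let $\rho=\lceil\sqrt{p+1}\rceil$ and $q=140\rho^2=O(p)$. In this section, time bounds omit factors $\operatorname{poly}(d,p,B,\log n)$.

**Lemma 8.** If polynomial kernel sums of degree $q$ in dimension $d+2$ take time $n^{2-\delta}$, then the Gauss transform takes time $n^{2-\delta/8}$.

*Proof.* Pairs at distance greater than $\rho$ may be omitted, because $e^{-\rho^2}\le2^{-p-1}$. On $[0,25\rho^2]$, the degree-$q$ Taylor polynomial of $e^{-z}$ has error at most $(25e\rho^2/q)^{q+1}\le2^{-p-1}$. Also
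$$\|x-y\|^2=\langle(x,\|x\|^2,1),(-2y,1,\|y\|^2)\rangle.$$
After clearing denominators, any subproblem whose target–source distances are at most $5\rho$ is thus a polynomial kernel sum.

Cut the sources into blocks of size $G=\lceil n^{\delta/4}\rceil$. Build a 2-approximate near-neighbor structure on each block [AI06], with preprocessing time $O(G^2)$ and query time $O(\sqrt G)$. Such a structure returns only sources within $2\rho$ of the query. With high probability it returns one whenever the block has a source within $\rho$.

Query every block with every target, in total time $n^2/\sqrt G$. Call a target *light* if at most $n/G^2$ blocks return a source. For each light target, sum directly over those blocks. This takes total time $n^2/G$.

Every other target has more than $n/G^2$ sources within $2\rho$. Sample $O(G^2\log n)$ sources as centers. With high probability each such target is within $2\rho$ of a center, and we assign it to one.

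For each center, consider its targets and all sources within $3\rho$ of it. These sources include every source within $\rho$ of those targets, and all target–source distances are at most $5\rho$. Solving these subproblems takes total time $G^2n^{2-\delta}$. ∎

*Proof of Theorem 1(c).* Combine Lemma 8 with (3). ∎

*Proof of Theorem 2.* If $p<\log n$, raise it to $\lceil\log n\rceil$; then $R\le4^p\le4n^2$. Now $q\ge\max(d+2,\log n)$. Since $R\ge(1+p/d)^d$ and $d\le p$,
$$(d+2)\log\frac{2q}{d+2}=O(\log R)=O(c\log n).$$
Apply Theorem 6 and Lemma 8. ∎

**Corollary 9.** Fix $a>0$, and suppose all distances between $n$ distinct bodies lie in $[2^{-p},2^p]$. The time bounds of Theorems 1(c) and 2 also hold for:

- computing the potentials $\sum_{j\ne i}w_j\|x_i-x_j\|^{-a}$ and their gradients, with error $2^{-p}\|w\|_1$;
- solving Laplacian systems with edge weights $\|x_i-x_j\|^{-a}$, to accuracy $2^{-p}$.

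*Proof.* On $[4^{-p},4^p]$, the function $z^{-a/2}$ can be approximated to any accuracy $2^{-O(p)}$ by an explicit sum of $O(p^2)$ terms $\omega e^{-tz}$, with $2^{-O(p)}\le\omega,t\le2^{O(p)}$ [BM10]. Each term is a Gauss transform on rescaled points at precision $O(p)$, minus a known diagonal contribution. When $d\le p$, raising $p$ by a constant factor raises $\log R$ by at most a constant factor.

Gradients are combinations of $d+1$ such sums with exponent $a+2$. For Laplacian systems, [ACSS20] give an almost-linear-time spectral sparsifier for these kernels. Preconditioned iteration then needs only $\operatorname{poly}(p,\log n)$ multiplications at precision $O(p+\log n)$. ∎

## 6. Proof of Theorem 3

**Lemma 10.** For all $C,\varepsilon>0$ there is an even integer $W\ge8$ such that the following holds for large $n$ and $m\le C\log n$. For $u\in\{0,1\}^m$ and $v\in[-1/W,1/W]^m$, the value $\psi(\langle u,v\rangle)$ is within $n^{-3}$ of a fixed sum of at most $n^\varepsilon$ products $u^\alpha\cdot(2\pi\mathrm iv)^\alpha/\alpha!$.

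*Proof.* Keep the Taylor terms of degree less than $K=\lceil\eta\log n\rceil$. By (1), there are at most $e^{2\sqrt{mK}}\le n^\varepsilon$ of them if $\eta$ is small. The error is at most $(2\pi eC/(\eta W))^K\le n^{-3}$ if $W$ is large. ∎

### Part (a)

Fix $\varepsilon\in(0,1)$, and choose $C_0$ such that $\#\mathrm{OV}_{C_0}$ has no $O(n^{2-\varepsilon/4})$-time algorithm. Suppose the Gauss transform takes time $O(n^{2-\varepsilon})$ for some $d\le p$ with $R\ge n^c$. We derive a contradiction when $c$ is large in terms of $\varepsilon$ and $C_0$. Note that $p\ge(c/2)\log n$, because $R\le4^p$.

*Step 1: $\#\mathrm{OV}$ reduces to parity sums.* Cut the vectors into $k$ chunks of constant length $h$, chosen so that $2^k\le2n^{\varepsilon/4}$. Let $\nu_t=[\langle a^{(t)},b^{(t)}\rangle\ne0]$. Then
$$[\langle a,b\rangle=0]=2^{-k}\sum_{r\in\{0,1\}^k}(-1)^{\sum_tr_t\nu_t}.$$
For fixed $r$, the exponent equals $\langle u,v\rangle$, where $u$ is the chunk encoding of $a$ and $v(t,s)=r_t[\langle s,b^{(t)}\rangle\ne0]$. These vectors have dimension $m\le C\log n$, with $C$ depending only on $C_0$ and $\varepsilon$. It therefore suffices to compute all sums $\sum_j(-1)^{\langle u_i,v_j\rangle}$ in time $O(n^{2-\varepsilon/2})$.

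*Step 2: the Gauss transform computes Fourier sums on a grid.* Let $X_i,Y_j\in\{0,\dots,U-1\}^{d'}$, where $d'\le d$ and $N=d'U^2\le p/10$. For $0/1$ weights,
$$H_i(z)=\sum_jw_jz^{\|X_i-Y_j\|^2}$$
is an integer polynomial of degree at most $N$. Its value at $z\in[1/2,1]$ is a Gauss transform on the points scaled by $\sqrt{\ln(1/z)}$. Rounding these points to $O(p)$ bits, we obtain that value with error at most $2n2^{-p}$.

Interpolate at the nodes $\frac12+\frac s{2N}$, for $0\le s\le N$. The $s$-th Lagrange polynomial has coefficients of magnitude at most
$$\frac{2^N(2N)^N}{s!(N-s)!}\le(8e)^N.$$
So each coefficient of $H_i$ is found with error at most $2n(N+1)(8e)^N2^{-p}<1/2$, and hence exactly. For any $\theta$,
$$\psi(\theta\langle X,Y\rangle)=\psi(\theta\|X\|^2/2)\,\psi(\theta\|Y\|^2/2)\,\psi(-\theta\|X-Y\|^2/2).$$
Splitting into bits, we can thus compute all sums $\sum_j\omega_j\psi(\theta\langle X_i,Y_j\rangle)$ with $|\omega_j|\le1$. The error is at most $n^{-3}$ and the time is $n^{2-\varepsilon+o(1)}$.

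*Step 3: packing parity sums into a grid.* Take $W$ from Lemma 10 with parameters $C$ and $\varepsilon/4$. Put
$$d'=\min(d,m),\qquad b=\lceil m/d'\rceil,\qquad U=W^b.$$
We claim that $d'U^2\le p/10$ for large $c$. If $d'=m$, then $b=1$, and the claim follows from $p\ge(c/2)\log n$. Otherwise $d'=d<m$, and $R\le(2ep/d)^d$ gives
$$d\log\frac p{10d}\ge(c-6C)\log n\ge4m\log W\ge2db\log W .$$

Pad $u$ and $v$ with zeros and view them as $d'\times b$ arrays. Define
$$X_t=\sum_{s=0}^{b-1}u_{ts}W^s,\qquad Y_t=\sum_{s=0}^{b-1}v_{ts}W^{b-1-s},\qquad\theta=\frac1{2W^{b-1}}.$$
Then $\theta\langle X,Y\rangle=\frac12\sum_{t,s,s'}W^{s-s'}u_{ts}v_{ts'}$. The terms fall into three groups:

- Those with $s>s'$ are integers, since $W$ is even.
- Those with $s=s'$ sum to $\langle u,v\rangle/2$.
- The rest sum to $\langle u,v'\rangle$, where $v'_{ts}=\frac12\sum_{s'>s}W^{s-s'}v_{ts'}\in[0,1/W]$.

Hence
$$(-1)^{\langle u,v\rangle}=\psi(\theta\langle X,Y\rangle)\,\psi(-\langle u,v'\rangle).$$
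Expand the last factor by Lemma 10, and apply Step 2 to each of its at most $n^{\varepsilon/4}$ terms. The total error is $o(1)$, so rounding gives the parity sums in time $O(n^{2-\varepsilon/2})$. This contradicts the choice of $C_0$. ∎

### Part (b)

Suppose $\#\mathrm{OV}_C$ takes time $O(n^{2-\varepsilon})$ for every $C$. We first show that, for every fixed $c$, the problem in Corollary 5(i) takes time $n^{2-\varepsilon/2}\operatorname{poly}(P,b,\log n)$. We may assume $P\le n$.

Split into bits and use Fourier inversion. It then suffices to compute sums $\sum_jw_j\psi(\langle u_i,\theta_j\rangle)$, with $\theta_j\in[0,1)^m$, to error $O(n^{-2})$.

Take $W$ from Lemma 10 with parameters $c$ and $\varepsilon/8$. Write $\theta_j=z_j/W+v_j'$, with $z_j$ integral and $v'_j\in[0,1/W)^m$. The lemma leaves at most $n^{\varepsilon/8}$ sums of the form $\sum_j\omega_j\psi(\langle u_i,z_j\rangle/W)$.

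Cut the coordinates into $k$ chunks of constant length, chosen so that $W^k=O(n^{\varepsilon/8})$. For each $r\in\mathbb Z_W^k$, consider the condition
$$\langle u_i^{(t)},z_j^{(t)}\rangle\equiv r_t\pmod W\quad\text{for all }t.$$
This condition fixes the phase. It holds exactly when the chunk encoding of $u_i$ is orthogonal to the vector with entries $[\langle s,z_j^{(t)}\rangle\not\equiv r_t]$. After splitting the $\omega_j$ into bits, this is $\#\mathrm{OV}$ in dimension $O(\log n)$; one extra coordinate removes the sources of weight zero. This proves the claim.

Now run the proof of Theorem 6 with this subroutine, taking $\eta$ small enough that (4) is at most $n^{\varepsilon/4}\operatorname{poly}(q,B)$. Polynomial kernel sums then have saving $\varepsilon/4$. By Lemma 8, the Gauss transform has saving $\varepsilon/32$ for every $c$. ∎

## References

- [AA22] A. Aggarwal, J. Alman. Optimal-degree polynomial approximations for exponentials and Gaussian kernel density estimation. CCC 2022.
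- [ACSS20] J. Alman, T. Chu, A. Schild, Z. Song. Algorithms and hardness for linear algebra on geometric graphs. FOCS 2020. arXiv:2011.02466.
- [AG24] J. Alman, Y. Guan. Finer-grained hardness of kernel density estimation. arXiv:2407.02372.
- [AI06] A. Andoni, P. Indyk. Near-optimal hashing algorithms for approximate nearest neighbor in high dimensions. FOCS 2006.
- [AW15] J. Alman, R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.
- [AWY15] A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.
- [BGGKU22] V. Bhargava, S. Ghosh, Z. Guo, M. Kumar, C. Umans. Fast multivariate multipoint evaluation over all finite fields. FOCS 2022.
- [BM10] G. Beylkin, L. Monzón. Approximation by exponential sums revisited. Appl. Comput. Harmon. Anal., 2010.
- [Chu26] N. Chukhin. Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231.
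- [Cla26] Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.
- [Cop82] D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput., 1982.
- [CW19] L. Chen, R. Williams. An equivalence class for orthogonal vectors. SODA 2019.
- [CZ24] T. Chan, D. W. Zheng. Hopcroft's problem, log* shaving, 2D fractional cascading, and decision trees. ACM Trans. Algorithms, 2024.
- [GR87] L. Greengard, V. Rokhlin. A fast algorithm for particle simulations. J. Comput. Phys., 1987.
- [GS91] L. Greengard, J. Strain. The fast Gauss transform. SIAM J. Sci. Stat. Comput., 1991.
- [KU11] K. Kedlaya, C. Umans. Fast polynomial factorization and modular composition. SIAM J. Comput., 2011.
- [Mat93] J. Matoušek. Range searching with efficient hierarchical cuttings. Discrete Comput. Geom., 1993.
- [Ope26] OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
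- [PT20] J. Phillips, W. M. Tai. Near-optimal coresets of kernel density estimates. Discrete Comput. Geom., 2020.
- [RT87] P. Raghavan, C. Thompson. Randomized rounding. Combinatorica, 1987.
- [SXY26] B. Saha, Y. Xu, C. Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887.
- [Wil14] R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014.
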